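\documentclass{amsart}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CP}{{\bf CP}^2}
\newcommand{\CPb}{\overline{\bf CP}{}^2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The Yamabe invariant of the blow-up of $S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Yamabe invariant, scalar curvature, self-dual harmonic forms}

\begin{abstract}
We prove that the Yamabe invariant of $(S^2\times S^2)\#\CPb=\CP\#2\CPb$ is $12\sqrt2\,\pi$, the same as that of $\CP$. More generally, a closed oriented 4-manifold with $b^+=1$ and $b^-=k\geq2$ has Yamabe invariant at most $4\pi\sqrt{2k+14}$. The proof rests on an inequality for pairs of self-dual harmonic forms, which allows one to interpolate between the estimates coming from two different spin$^c$ structures.
\end{abstract}
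\maketitle

\section{Introduction}

Let $M$ be a closed connected 4-manifold and let $g$ be a metric on $M$ with scalar curvature $s$. The Yamabe constant of its conformal class is
$$Y(M,[g])=\inf_{u\neq0}\frac{\mathcal E(u)}{\|u^2\|},\qquad \mathcal E(u)=\int_M 6|\nabla u|^2+su^2 ,$$
where $u\in W^{1,2}(M)$ and $\|\cdot\|$ always denotes the $L^2$ norm. The supremum $Y(M)$ of these numbers over all conformal classes is the {\it Yamabe invariant}, introduced by O. Kobayashi \cite{Kobayashi} and R. Schoen \cite{Schoen}. By a theorem of T. Aubin \cite{Aubin}, $Y(M)\leq Y(S^4)=8\sqrt6\,\pi$.

Few positive values of $Y(M)$ are known, since an upper bound requires a good test function for every conformal class. In dimension three H. Bray and A. Neves \cite{BN} computed the invariant of ${\bf RP}^3$, and other spherical space forms are treated in the recent preprints of J. Loren \cite{Loren} and of L. Mazurowski, T. Wang, X. Yao and X. Zhou \cite{MWYZ}. In dimension four C. LeBrun \cite{LeBrun} proved that $Y(\CP)=12\sqrt2\,\pi$. M. Gursky and C. LeBrun \cite{GL} then showed that
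\begin{equation}\label{GL}
Y(M,[g])\leq 4\sqrt2\,\pi\,\|c^+\|
\end{equation}
whenever $c$ is the first Chern class of a spin$^c$ structure and $c^2$ exceeds the signature of $M$. Here $c^+$ is the projection of $c$ to the space $\mathcal H^+$ of self-dual harmonic 2-forms. As far as we know, $S^4$ and $\CP$ have remained the only simply connected 4-manifolds whose Yamabe invariant is positive and has been computed. We refer to \cite{LeBrun2} for the problem on rational surfaces.

In this article we go beyond what (\ref{GL}) can give. We will prove:

\begin{thm}\label{main}
Let $M$ be a closed connected oriented 4-manifold with $b^+=1$ and $b^-=k\geq2$. Then
$$Y(M)\leq4\pi\sqrt{2k+14}.$$
\end{thm}

We will use both orientations of $M$. For the metrics not covered by (\ref{GL}) in the given orientation, the opposite orientation provides a sequence of classes whose projections $c^+$ are closely spaced along a line. The bound we want is the one that (\ref{GL}) would give for the point of this line nearest to the origin. That point does not in general come from a spin$^c$ structure, so we have to interpolate between its two neighbors. For $\eta\in\mathcal H^+$, $\eta\ne0$, let
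$$\Phi(\eta)=\int_M s|\eta|+\frac{|\nabla\eta|^2}{|\eta|}.$$
The test function $|\eta|^{1/2}$ shows that $\Phi(\eta)\geq Y(M,[g])\|\eta\|$, and each of the two neighbors produces a form for which $\Phi$ is small. The main step, carried out in Section 4, is to show that two different forms cannot both be close to equality.

\begin{thm}\label{pair}
Let $(M,g)$ be a closed connected oriented Riemannian 4-manifold with $Y(M,[g])>0$. Let $\eta_1,\eta_2\in\mathcal H^+$ be linearly independent, and let $p_1,p_2>0$ with $p_1+p_2=1$. After multiplying $\eta_1$ and $\eta_2$ by suitable positive constants, one has
$$p_1\Phi(\eta_1)+p_2\Phi(\eta_2)\geq Y(M,[g])\left(\theta+\sqrt{\max\{\|m\|^2-2\theta^2,0\}}\right),$$
where $m=p_1\eta_1+p_2\eta_2$ and $\theta=\frac38p_1p_2\|\eta_1-\eta_2\|$.
\end{thm}

What matters is that the gain is linear in $\|\eta_1-\eta_2\|$, with an explicit constant.

Consider now the case $k=2$. The Fubini--Study metric is Einstein, so it realizes its Yamabe constant \cite{Obata}, which is $12\sqrt2\,\pi$. It is proved in \cite{Kobayashi} that $Y(S^1\times S^3)=Y(S^4)$, and that $Y(M_1\#M_2)\geq\min\{Y(M_1),Y(M_2)\}$ when the invariants are positive. Together with Theorem \ref{main} this gives:

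\begin{thm}\label{value}
The blow-up $(S^2\times S^2)\#\CPb=\CP\#2\CPb$ has Yamabe invariant
$$Y(\CP\#2\CPb)=12\sqrt2\,\pi .$$
The same holds for its connected sum with any number of copies of $S^1\times S^3$.
\end{thm}

{\bf Remark}: This work started from an observation of J. Petean \cite{Petean}. The product $g_0+\delta g_0$ of round metrics on $S^2\times S^2$ becomes unstable in its conformal class when $\delta$ drops below $1/2$. Petean noticed that the Yamabe functional equals $12\sqrt2\,\pi$ exactly at that point. The same threshold organizes our proof. On a blow-up of $S^2\times S^2$, let $\epsilon$ be the smaller period of the unit self-dual harmonic form on the two spheres. Then (\ref{GL}) bounds the Yamabe constant by $4\sqrt2\,\pi(2\epsilon+1/\epsilon)$, the value of the functional at $g_0+\delta g_0$ with $\delta=2\epsilon^2$. Theorem \ref{pair} is needed only for $\delta<1/2$.

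{\bf Remark}: For $k=3,4$ we do not claim that Theorem \ref{main} is sharp, and for $k\geq5$ it follows from Aubin's bound. We have not been able to close the gap $12\sqrt2\,\pi\leq Y(\CP\#\CP)\leq8\sqrt5\,\pi$ of \cite{GL}. There the relevant classes are at distance $2$, and Theorem \ref{pair} is not strong enough.

\section{Self-dual forms and spinors}

Let $S^\pm$ be the (locally defined) spinor bundles, with Dirac operator $D$. For $\psi\in S^+$ define $q(\psi)\in\Lambda^+$ by $\la\sqrt{-1}\,\alpha\cdot\psi,\psi\ra=\sqrt2\,\la\alpha,q(\psi)\ra$ for all real 2-forms $\alpha$. Then $|q(\psi)|=|\psi|^2$.

We will compute at a point, in a frame which is parallel at that point, using the standard quaternionic model. The tangent space and $S^\pm$ are identified with ${\bf H}$. Clifford multiplication $S^+\to S^-$ is left multiplication, and the complex structure of $S^\pm$ is right multiplication by $j$. The space $\Lambda^+$ is identified isometrically with ${\rm Im}\,{\bf H}$, in such a way that $q(\psi)=\psi j\bar\psi$. For any ${\bf H}$-valued function put $Df=\sum e_a\partial_af$, where $e_a$ is an orthonormal basis of ${\bf H}$. On spinors this is the Dirac operator, and a self-dual form $z$ is closed if and only if $Dz=0$. Inner products of quaternions are Euclidean, and ${\bf C}={\bf R}+{\bf R}i$. If $f$ is ${\bf C}$-valued, then $|Df|^2+|D\bar f|^2=2|\nabla f|^2$.

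Suppose that the value of $\psi$ at the point lies in ${\bf C}\setminus\{0\}$. Write $\psi=w(1+\sigma j+\tau k)$, where $w$ is complex and $\sigma,\tau$ are real and vanish at the point. To first order,
$$z:=q(\psi)=w^2j-2|w|^2\tau\, i .$$
Let $S=(D\sigma)j$, $R=(D\tau)k$ and $K=(Dz)j^{-1}$. At the point we have
\begin{equation}\label{K}
K=2(Dw+R\bar w)w,\qquad \frac{|\nabla z|^2}{|z|}=4|\nabla w|^2+4|R\bar w|^2 .
\end{equation}
Also $D\psi=Dw+(R+S)\bar w$ and $|\nabla\psi|^2=|\nabla w|^2+|R\bar w|^2+|S\bar w|^2$. Expanding, we find
\begin{equation}\label{one}
4|\nabla\psi|^2-4|D\psi|^2=6|Dw|^2+2|D\bar w|^2-4\la K,(Dw)\bar w^{-1}+S\ra .
\end{equation}
If $z$ is closed then $K=0$, and (\ref{one}) equals $|\nabla z|^2/|z|$. We will use twice the inequality
\begin{equation}\label{CS}
6|X|^2+2|X'|^2\geq\tfrac32|X+X'|^2 .
\end{equation}
With $X=(Dw)\bar w$ and $X'=(D\bar w)w$ it gives the refined Kato inequality of W. Seaman \cite{Seaman}: $|\nabla z|^2\geq\frac32|\nabla|z||^2$ for closed $z$.

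We recall that the zero set of a nonzero harmonic form on $M$ has Hausdorff dimension at most 2 \cite{Bar}.

\begin{lem}\label{finite}
If $\eta\in\mathcal H^+$ and $\eta\neq0$, then $Y(M,[g])\|\eta\|\leq\Phi(\eta)<\infty$.
\end{lem}

\begin{proof}
Let $f=(|\eta|^2+\delta)^{1/2}$, so that $|\nabla f|^2\leq\frac23|\nabla\eta|^2$. The Bochner formula gives $\Delta f\geq|\nabla\eta|^2/(3f)-C|\eta|$. Integrating and letting $\delta\to0$ shows that $\Phi(\eta)$ is finite. For the lower bound use the test function $f^{1/2}$ and let $\delta\to0$.
\end{proof}

Now fix $p_1,p_2>0$. Call a pair $(z_1,z_2)$ of smooth self-dual forms on an open set $U$ {\it admissible} if $p_1z_1+p_2z_2$ is closed and the segment $[z_1,z_2]\subset\Lambda^+$ does not contain $0$ at any point. Locally there are smooth spinors $\psi_n$, $n=1,2$, with $q(\psi_n)=z_n$ and with real positive Hermitian product. They are unique up to a common phase. Define
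$$G(z_1,z_2)=\sum p_n\left(s|\psi_n|^2+4|\nabla\psi_n|^2-4|D\psi_n|^2\right).$$
At a given point choose the frame so that $z_1,z_2\in{\bf C}j$. After a constant change of the common phase we have $\psi_1,\psi_2\in{\bf C}$ at the point, and the notation above applies to each of them. Their Hermitian product there is ${\rm Re}(\bar w_1w_2)>0$. Put
$$J=(Dw_1)w_2-(Dw_2)w_1 .$$

\begin{lem}\label{G}
The function $G$ does not depend on the common phase, and
\begin{equation}\label{two}
G(z_1,z_2)=\sum p_n\left(s|z_n|+6|Dw_n|^2+2|D\bar w_n|^2\right)-\frac{4p_1\la K_1,J\ra}{{\rm Re}(\bar w_1w_2)} .
\end{equation}
If both forms are closed, then $G=\sum p_n(s|z_n|+|\nabla z_n|^2/|z_n|)$.
\end{lem}

\begin{proof}
Write $\bar w_1w_2=|w_1w_2|e^{-i\alpha}$ and $X_n=(Dw_n)\bar w_n^{-1}$. The $j$-component of $\bar\psi_1\psi_2$ vanishes identically. To first order this says that $\sigma_1-\sigma_2=(\tau_1+\tau_2)\tan\alpha$, so
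$$S_1-S_2=(R_1+R_2)\,i\tan\alpha .$$
By (\ref{K}), $R_n=K_n/(2|w_n|^2)-X_n$. Since $p_2K_2=-p_1K_1$ and $\la K_1,K_1i\ra=0$, the last terms of (\ref{one}), weighted by $p_n$, add up to
$$-4p_1\la K_1,\,X_1(1-i\tan\alpha)-X_2(1+i\tan\alpha)\ra .$$
As $1-i\tan\alpha=\bar w_1w_2/{\rm Re}(\bar w_1w_2)$, this proves (\ref{two}). The 1-jets of the $w_n$ are determined up to a common sign by the forms and the frame, so $G$ is independent of the phase. The last statement follows from (\ref{K}).
\end{proof}

\begin{lem}\label{null}
Let $(z_1,z_2)$ and $(z_1',z_2')$ be admissible pairs which agree outside a compact subset of $U$. Assume that $z_n'\in[z_1,z_2]$ and $\sum p_nz_n'=\sum p_nz_n$. Then
$$\int_U G(z_1,z_2)-G(z_1',z_2')=0 .$$
\end{lem}

\begin{proof}
By the Lichnerowicz formula, $s|\psi|^2+4|\nabla\psi|^2-4|D\psi|^2=4\,{\rm div}\,V_\psi$, where
$$\la V_\psi,X\ra={\rm Re}\la\nabla_X\psi+X\cdot D\psi,\psi\ra .$$
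This is the vector field used by E. Witten \cite{Witten} for the positive mass theorem. Multiplying $\psi$ by $e^{\sqrt{-1}f}$ adds $\sqrt2\,\la X\wedge df,q(\psi)\ra$ to $\la V_\psi,X\ra$.

Choose the spinors $\psi_n'$ with $q(\psi_n')=z_n'$ which have positive Hermitian product with $\psi_1$. At a given point, in the frame chosen above, they lie in the acute sector of ${\bf C}$ between $\psi_1$ and $\psi_2$. Hence their own product is positive, and they can be used to compute $G(z_1',z_2')$. Because $\sum p_nz_n'=\sum p_nz_n$, the field $\sum p_n(V_{\psi_n}-V_{\psi_n'})$ is unchanged when the four spinors are multiplied by a common phase. It is therefore globally defined on $U$. It has compact support, and the divergence theorem applies.
\end{proof}

\section{Harmonic forms of small energy; the Dirac equation}

The next result is a refinement of (\ref{GL}). For $b^+=1$ it is essentially the estimate of LeBrun \cite{LeBrun}, and for an almost-K\"ahler form and its Chern class it is an equality, due to D. Blair \cite{Blair}. The proof is an elementary version of the wall-crossing argument of Seiberg--Witten theory \cite{KM}, with a finite-dimensional approximation as in \cite{Furuta}.

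\begin{thm}\label{dirac}
Let $(M,g)$ be closed, connected and oriented, with $s>0$. Let $c\in H^2(M,{\bf Z})/{\rm torsion}$ be a characteristic element such that $c^2$ exceeds the signature of $M$. Then there is a nonzero $\eta\in\mathcal H^+$ with
$$\Phi(\eta)\leq4\sqrt2\,\pi\,\la c^+,\eta\ra_{L^2}.$$
\end{thm}

\begin{proof}
Choose a spin$^c$ structure with Chern class $c$. Let $A_0$ be a connection with harmonic curvature on its determinant bundle, and let $D_0$ be the Dirac operator. The hypothesis on $c^2$ says that $D_0$ has positive index.

For $r>0$ let $\Pi_r$ be the projection onto the span of the self-dual eigenforms of the Hodge Laplacian with eigenvalues in $(0,r]$. This finite-dimensional space lies in the image of $d^+$, and we fix a linear right inverse of $d^+$ on it. For a nonzero spinor field $\psi$ we obtain a smooth 1-form $a(\psi)$ with
$$d^+a(\psi)=-r\,\Pi_rq(\psi)/\|q(\psi)\| .$$
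For fixed $r$ these 1-forms stay in a bounded subset of a finite-dimensional space. Let $A(\psi)=A_0-2\pi\sqrt{-1}\,a(\psi)$.

We claim that $D_{A(\psi)}\psi=0$ has a nonzero solution. Let $V_l^\pm$ be the span of the eigensections of $D_0^2$ in $S^\pm$ with eigenvalue at most $l$, and let $\pi_l$ be the projection onto $V_l^-$. Then $\dim V_l^+>\dim V_l^-$. The map $\psi\mapsto\pi_lD_{A(\psi)}\psi$ is odd and continuous on the unit sphere of $V_l^+$, so by the Borsuk--Ulam theorem it has a zero $\psi_l$. We have $D_0V_l^+\subset V_l^-$, and the $\pi_l$ are uniformly bounded on $L^2$ and on $W^{1,2}$. Elliptic estimates therefore bound $\psi_l$ in $W^{2,2}$. A subsequence converges in $W^{1,2}$ to a nonzero solution, which is smooth.

Rescale this solution so that $q_r=q(\psi)$ has $\|q_r\|=1$. The Lichnerowicz formula gives
\begin{equation}\label{lich}
\int_M4|\nabla_A\psi|^2+s|\psi|^2=4\sqrt2\,\pi\left(\la c^+,q_r\ra_{L^2}-r\|\Pi_rq_r\|^2\right).
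\end{equation}
Since $s>0$ and $\int|\psi|^4=1$, the Sobolev inequality bounds the left side below by a positive constant independent of $r$. Hence $\|\Pi_rq_r\|\to0$ as $r\to\infty$, and a subsequence of the $q_r$ converges weakly in $L^2$ to some $\eta\in\mathcal H^+$ with $\la c^+,\eta\ra_{L^2}>0$.

As $|\nabla q_r|\leq2|\psi||\nabla_A\psi|$, the $q_r$ are bounded in $W^{1,4/3}$. So we may assume that they converge in $L^1$ and almost everywhere. For $\delta>0$ the tensors $(|q_r|+\delta)^{-1/2}\nabla q_r$ then converge weakly in $L^2$ to $(|\eta|+\delta)^{-1/2}\nabla\eta$. By (\ref{lich}) and lower semicontinuity,
$$\int_Ms|\eta|+\frac{|\nabla\eta|^2}{|\eta|+\delta}\leq4\sqrt2\,\pi\la c^+,\eta\ra_{L^2}.$$
Now let $\delta\to0$.
\end{proof}

\section{Proof of Theorem \ref{pair} and the construction of three test functions}

Let $\zeta=\eta_1-\eta_2$, so that $\eta_1=m+p_2\zeta$ and $\eta_2=m-p_1\zeta$. Where $\zeta$ is small, the integrand of $\sum p_n\Phi(\eta_n)$ sees it only quadratically. To get a linear gain we will pull the two forms apart, keeping $m$ fixed, until their difference is of order $|\zeta|^{1/2}$. Lemma \ref{null} will show that this does not change the integral of $G$. In this section $C$ denotes constants depending only on $p_1,p_2$, and $\hat z=z/|z|$.

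At a point where $\zeta\neq0$, let $\xi$ be the positive multiple of $\zeta$ determined by
\begin{equation}\label{stretch}
z_1=m+p_2\xi,\qquad z_2=m-p_1\xi,\qquad L=|z_1|+|z_2|,\qquad|\xi|^2=L|\zeta| .
\end{equation}
To see that this makes sense, regard $L$ as a function of $t=|\xi|$. It is 1-Lipschitz and $L\geq t$, so $t/L$ is nondecreasing. Thus $t^2/L$ increases from $0$ to $\infty$, with derivative at least $t/L$. Where $\zeta=0$ we set $\xi=0$. Then $\xi$ depends continuously on $(\eta_1,\eta_2)$. Where $L>0$ we put
$$\rho=|\xi|/L=\sin\vartheta,\qquad x=(|z_1|-|z_2|)/L ,$$
with $0\le\vartheta\le\pi/2$. We have $|x|\leq\rho\leq1$ and $\zeta=\rho\xi$.

Every $z\in[z_1,z_2]$ satisfies $2|z|\geq L-|\xi|=(1-\rho)L$. Since $|z_n-\eta_n|\leq(1-\rho)L$, it follows that
\begin{equation}\label{comp}
\tfrac13|z_n|\leq|z|\leq3|z_n|\qquad\mbox{for all }z\in[\eta_n,z_n].
\end{equation}
Let $M'$ be the set where none of $\eta_1,\eta_2,\zeta$ vanishes. On $M'$ the forms $z_n$ do not vanish, and they are smooth by the implicit function theorem. Let $U=\{\rho<1\}\cap M'$. The pairs $(z_1,z_2)$ and $(\eta_1,\eta_2)$ are admissible on $U$. On $M'\setminus U$ we have $z_n=\eta_n$, and $\eta_1$ is a negative multiple of $\eta_2$.

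\begin{lem}\label{integrable}
The function $\mathcal N=\sum|\nabla z_n|^2/|z_n|$ is integrable on $M'$.
\end{lem}

\begin{proof}
Let $\mathcal N_0$ be the sum of $|\nabla\eta|^2/|\eta|$ over $\eta=\eta_1,\eta_2,\zeta$. It is integrable by Lemma \ref{finite}. Differentiating $|\xi|^2=L|\zeta|$ and $\xi=|\xi|\hat\zeta$, we get
$$|\nabla\xi|\leq\frac3{2\rho}|\nabla\zeta|+\frac12|\nabla L|\leq\frac3{2\rho}|\nabla\zeta|+|\nabla m|+\frac12|\nabla\xi| .$$
Since $|\zeta|=\rho^2L$, this gives $|\nabla z_n|^2\leq CL\mathcal N_0$, which takes care of the larger of the two forms.

Suppose for instance that $|z_2|\leq|z_1|$. Then $L-|\xi|\leq2|z_2|$ and $|\hat z_1-\hat\xi|\leq2|z_2|/|z_1|$. Differentiating $\eta_2=z_2+p_1(L-|\xi|)\xi/L$, we obtain
$$\nabla\eta_2=\nabla z_2+p_1\rho\,\la\hat z_2+\hat\xi,\nabla z_2\ra\,\hat\xi+O\big(|z_2|\sqrt{\mathcal N_0/L}\,\big).$$
The endomorphism of $\Lambda^+$ applied here to $\nabla z_2$ is bounded, and its determinant is $1+p_1\rho(1+\la\hat z_2,\hat\xi\ra)\geq1$. So its inverse is bounded, and (\ref{comp}) gives $|\nabla z_2|^2/|z_2|\leq C\mathcal N_0$.
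\end{proof}

We now apply the notation of Section 2 to $(z_1,z_2)$, at a point of $U$. To first order, $|z_n|=|w_n|^2$ and $|\xi|=|w_1^2-w_2^2|$. It follows that $|w_1\pm w_2|^2=L(1\pm\cos\vartheta)$, and we can write
$$\frac{w_1-w_2}{w_1+w_2}=\tan(\vartheta/2)\,e^{i\varphi},\qquad x=\rho\cos\varphi,\qquad{\rm Re}(\bar w_1w_2)=\tfrac12L\cos\vartheta .$$
In particular $L\cos^2\vartheta\leq4|z_n|$. Let $A=D\vartheta$, $B=\rho\,D\varphi$ and $J'=(D\bar w_1)\bar w_2-(D\bar w_2)\bar w_1$. Logarithmic differentiation of the first identity and of its conjugate gives
\begin{equation}\label{J}
J=\frac{A+Bi}{2\rho}(w_1^2-w_2^2),\qquad|J|=\frac L2|A+Bi|,\qquad|J'|=\frac L2|A-Bi| .
\end{equation}
Since $\rho\xi$ and $m$ are closed,
\begin{equation}\label{Dxi}
D\xi=-\cot\vartheta\,A\,\xi,\qquad K_1=-p_2\cot\vartheta\,A\,(w_1^2-w_2^2).
\end{equation}

\begin{lem}\label{equal}
The function $G(z_1,z_2)$ is integrable on $U$, and $\int_UG(z_1,z_2)=\int_UG(\eta_1,\eta_2)$.
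\end{lem}

\begin{proof}
The function $L\rho\cos\vartheta$, extended by zero where $L=0$, is continuous on $M$ and positive exactly on $U$. Fix a smooth $f:{\bf R}\to[0,1]$ with $f=0$ on $(-\infty,1]$ and $f=1$ on $[2,\infty)$. Put
$$\chi_\delta=\rho+(1-\rho)f(L\rho\cos\vartheta/\delta),\qquad z_1^\delta=m+p_2\chi_\delta\xi,\qquad z_2^\delta=m-p_1\chi_\delta\xi .$$
Lemma \ref{null} gives $\int_UG(z_1^\delta,z_2^\delta)=\int_UG(\eta_1,\eta_2)$. Near any point of $U$ we have $z_n^\delta=z_n$ for small $\delta$. By dominated convergence it is enough to show that $|G(z_1^\delta,z_2^\delta)|\leq C(\mathcal N+|s|L)$.

By (\ref{K}) and (\ref{J}), $|\nabla\vartheta|+|\nabla L|/L\leq C\sqrt{\mathcal N/L}$. Using $1-\chi_\delta\leq1-\rho\leq\cos^2\vartheta$ and (\ref{Dxi}), we get
$$|\xi||\nabla\chi_\delta|+(1-\chi_\delta)|\nabla\xi|+|D\xi|\leq C\cos\vartheta\,\sqrt{L\mathcal N}.$$
Hence $|Dz_1^\delta|$ and $|\nabla(z_n^\delta-z_n)|$ satisfy the same bound. By (\ref{comp}) and $L\cos^2\vartheta\leq4|z_n|$, it follows that $|\nabla z_n^\delta|^2/|z_n^\delta|\leq C\mathcal N$. This bounds the sum in (\ref{two}) for the pair $(z_1^\delta,z_2^\delta)$, and it bounds the corresponding $J$ by $C\sqrt{L\mathcal N}$. Finally, the angle between $z_1^\delta$ and $z_2^\delta$ is at most the angle between $z_1$ and $z_2$. So by (\ref{comp}) the denominator in (\ref{two}) is at least $\frac16L\cos\vartheta$, and the last term is also bounded by $C\mathcal N$.
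\end{proof}

We can now define the test functions. Let
$$b=p_1-p_2,\qquad N=4p_1p_2=1-b^2,\qquad\ell=1+bx,\qquad W=\sum p_n|z_n|=\tfrac12L\ell ,$$
and consider the ${\bf R}^2$-valued function
$$v=(v_1,v_2)=\sqrt{\frac{3N}{16\,\ell}}\ \Big(\rho,\frac x{\sqrt2}\Big).$$
Since $N/\ell\leq2$, we have $|v|^2\leq9/16$. Set
$$u_0=\sqrt W\,v_1,\qquad u_\pm=\sqrt{W/2}\,\left(\sqrt{1-|v|^2}\pm v_2\right),$$
and let these functions be zero where $L=0$. They are continuous on $M$ and smooth on $M'$, and
\begin{equation}\label{u}
u_0^2+u_+^2+u_-^2=W,\qquad u_0^2=\tfrac38p_1p_2|\zeta| .
\end{equation}
Sums over $\nu$ will run over $\{0,+,-\}$.

\begin{lem}\label{pointwise}
On $U$ we have $G(z_1,z_2)\geq\sum_\nu(6|\nabla u_\nu|^2+su_\nu^2)$.
\end{lem}

\begin{proof}
Let $X=\sum p_n(Dw_n)\bar w_n$ and $X'=\sum p_n(D\bar w_n)w_n$, so that $X+X'=DW$. Lagrange's identity reads
$$W\sum p_n|Dw_n|^2=|X|^2+p_1p_2|J|^2,\qquad W\sum p_n|D\bar w_n|^2=|X'|^2+p_1p_2|J'|^2 .$$
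By (\ref{J}) and (\ref{Dxi}), the last term of (\ref{two}), including its sign, is $NL\la A,A+Bi\ra$. Put $\mu=2+2/\ell$. Using (\ref{CS}) and (\ref{J}) we arrive at
$$G\geq sW+6|\nabla\sqrt W|^2+\tfrac12NL\left[\mu\left(|A|^2+|B|^2+\la A,Bi\ra\right)-2|B|^2\right].$$

On the other hand,
$$\sum|\nabla u_\nu|^2=|\nabla\sqrt W|^2+W|\nabla v|^2+W\big|\nabla\sqrt{1-|v|^2}\big|^2\leq|\nabla\sqrt W|^2+\frac{W|\nabla v|^2}{1-|v|^2}.$$
We have $D\rho=\cos\vartheta\,A$, $Dx=\cos\vartheta\cos\varphi\,A-\sin\varphi\,B$ and $1-bx/(2\ell)=\mu/4$. With $\Lambda=\frac98(1-|v|^2)^{-1}$, this gives $6W|\nabla v|^2/(1-|v|^2)=\frac12NL\,Q$, where
$$Q=\Lambda\Big|\frac\mu4\cos\vartheta\,A+\frac{b\rho}{2\ell}\sin\varphi\,B\Big|^2+\frac{\Lambda\mu^2}{32}\big|\cos\vartheta\cos\varphi\,A-\sin\varphi\,B\big|^2 .$$
Let $(Q_{ab})$ be the real symmetric $2\times2$ matrix of this form in the variables $A,B$. Regard ${\bf H}$ as a complex vector space by right multiplication by $i$. It is then enough to prove that the Hermitian matrix
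$$\mathcal M=\begin{pmatrix}\mu-Q_{11}&-Q_{12}+i\mu/2\\-Q_{12}-i\mu/2&\mu-2-Q_{22}\end{pmatrix}$$
is positive definite for all $|b|<1$, $0<\vartheta<\pi/2$ and $\varphi\in{\bf R}$. This set of parameters is connected, and the first entry is positive when $\vartheta$ is close to $\pi/2$. So it suffices to show that $\det\mathcal M>0$ throughout.

Let $y=\rho\sin\varphi$ and $P=\cos^2\vartheta\sin^2\varphi$. Then $\cos^2\vartheta=1-x^2-y^2$ and $y^2+P=\sin^2\varphi\leq1$. We have
$$Q_{11}=\frac{\Lambda\mu^2}{32}(3\cos^2\vartheta-P),\qquad Q_{22}=\frac{\Lambda b^2y^2}{4\ell^2}+\frac{\Lambda\mu^2}{32}(y^2+P),$$
and $\det(Q_{ab})=\Lambda^2\mu^2P/32$. Substitute these in
$$\det\mathcal M=\tfrac34\mu^2-2\mu-(\mu-2)Q_{11}-\mu Q_{22}+\det(Q_{ab}).$$
The result is $2\ell^2\mu^{-1}\det\mathcal M=\ell(3-\ell)-\frac12\Lambda Z$, where
$$Z=\tfrac32(\ell+1)(1-x^2-y^2)+\left(b^2+\tfrac12(\ell+1)^2\right)y^2+\tfrac12\ell(\ell+1)\left(1-\tfrac12\Lambda\right)P .$$
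Multiply by $1-|v|^2$, and note that $\ell|v|^2=\frac3{16}N(\frac32x^2+y^2)$. We see that $\det\mathcal M$ has the sign of
$$\mathcal D=(3-\ell)\left(\ell-\tfrac3{16}N(\tfrac32x^2+y^2)\right)-\tfrac9{16}Z .$$
Put $d=bx$, so that $|d|\le1$, $\ell=1+d$ and $Nx^2=x^2-d^2$. Expanding,
$$\frac{32\,\mathcal D}{\ell}=10-5d+27d^2+36Nx^2+(6N-9d)y^2-9\left(1-\tfrac12\Lambda\right)(2+d)P .$$
Since $\Lambda\geq9/8$, we have $9(1-\frac12\Lambda)<4$. Also $9d\leq4(2+d)$ fails only if $d>8/5$, and $y^2+P\leq1$. Therefore
$$\frac{32\,\mathcal D}{\ell}\geq10-5d+27d^2-4(2+d)=2-9d+27d^2 .$$
The last polynomial has negative discriminant, so it is positive.
\end{proof}

\begin{proof} {\bf (Theorem \ref{pair})}
We first deal with $M'\setminus U$. Let $f=|\eta_1|/|\eta_2|$. The form $\eta_1+f\eta_2$ vanishes on this set, so its derivative vanishes at almost every point of it. At such a point $(Df)\eta_2=0$, hence $\nabla f=0$, and $\eta_1$ agrees to first order with a constant multiple of $\eta_2$. By homogeneity each $u_\nu$ then agrees to first order with a constant multiple of $|\eta_2|^{1/2}$. The refined Kato inequality gives
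$$\sum_\nu(6|\nabla u_\nu|^2+su_\nu^2)\leq\sum p_n\left(s|\eta_n|+|\nabla\eta_n|^2/|\eta_n|\right)$$
almost everywhere on $M'\setminus U$.

By Lemmas \ref{equal} and \ref{pointwise}, the same inequality holds after integration over $U$. In particular $\nabla u_\nu\in L^2(M')$. The closed set $M\setminus M'$ has Hausdorff dimension at most 2, so it is removable and $u_\nu\in W^{1,2}(M)$. Thus
\begin{equation}\label{three}
p_1\Phi(\eta_1)+p_2\Phi(\eta_2)\geq\sum_\nu\mathcal E(u_\nu)\geq Y(M,[g])\left(\|u_0^2\|+\|u_+^2\|+\|u_-^2\|\right).
\end{equation}

Now apply the construction to $(t\eta_1,(1-t)\eta_2)$ for $t\in[0,1]$. The number $\|u_+^2\|-\|u_-^2\|$ depends continuously on $t$. It is positive at $t=1$, where $x=1$, and negative at $t=0$, where $x=-1$. So after multiplying the forms by positive constants we can assume that $\|u_+^2\|=\|u_-^2\|$. Then
$$\left(\|u_+^2\|+\|u_-^2\|\right)^2=2\int_Mu_+^4+u_-^4=\int_MW^2\left[(1-v_1^2)^2+4v_2^2(1-|v|^2)\right].$$
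Since $v_2^2\leq v_1^2/2$, we have $4v_2^2|v|^2\leq3v_1^4$. So the integrand is at least
$$W^2-2W^2(v_1^2-2v_2^2)-2u_0^4=W^2-\frac{3\ell}8\cdot\frac{NL^2}4(\rho^2-x^2)-2u_0^4 .$$
From $m=p_1z_1+p_2z_2$ we get $|m|^2=W^2-\frac14NL^2(\rho^2-x^2)$. As $\ell\leq2$, the integrand is at least $|m|^2-2u_0^4$. By (\ref{u}), $\|u_0^2\|=\theta$, and the theorem follows from (\ref{three}).
\end{proof}

\section{The two orientations: proof of Theorem \ref{main}}

We first derive the interpolation statement announced in the introduction. A class will be called {\it good} if it satisfies the hypotheses on $c$ in Theorem \ref{dirac}.

\begin{lem}\label{chord}
Let $(M,g)$ be closed, connected and oriented, with $s>0$. Suppose that there are good classes $c_1,c_2$ such that, in some orthonormal basis of $\mathcal H^+$,
$$c_1^+=(r,t_1,0,\dots,0),\qquad c_2^+=(r,-t_2,0,\dots,0),$$
with $r\geq3$, $t_1,t_2\geq0$ and $t_1+t_2<1$. Then $Y(M,[g])\leq4\sqrt2\,\pi r$.
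\end{lem}

\begin{proof}
Assume the contrary. Lemma \ref{finite} and Theorem \ref{dirac} give forms $\eta_1=(\alpha_1,\beta_1,\dots)$ and $\eta_2=(\alpha_2,-\beta_2,\dots)$ in $\mathcal H^+$ with
\begin{equation}\label{budget}
r\|\eta_n\|<\frac{\Phi(\eta_n)}{4\sqrt2\,\pi}\leq r\alpha_n+t_n\beta_n .
\end{equation}
In particular $\beta_n>0$. So we can increase the $t_n$, keeping (\ref{budget}), until both are positive and $t_1+t_2=1$.

Let $a_n=\arctan(t_n/r)$, so that $a_1+a_2\leq1/3$. By (\ref{budget}) the polar angle of $(\alpha_n,\beta_n)$ lies in $(0,2a_n)$. Hence $\eta_1$ and $\eta_2$ are linearly independent. We apply Theorem \ref{pair} with $p_1=t_2$ and $p_2=t_1$. The rescaling does not affect (\ref{budget}), and we can also assume that $\|m\|=1$. Let
$$T=\frac{p_1\Phi(\eta_1)+p_2\Phi(\eta_2)}{4\sqrt2\,\pi r}.$$
From (\ref{budget}) and $r\geq3$,
\begin{equation}\label{T1}
T\leq\|m\|+\tfrac13p_1p_2(\beta_1+\beta_2)\leq1+\tfrac89\theta .
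\end{equation}

We need a second bound for large $\theta$. Let $\Omega$ be the vector in the first coordinate plane with length $r/\cos(a_1+a_2)$ and polar angle $a_1-a_2$. The vector $\Omega-(r,t_1)$ is orthogonal to $(\cos2a_1,\sin2a_1)$ and has nonnegative first coordinate. So its inner product with $\eta_1$ is nonnegative. The same holds for $\Omega-(r,-t_2)$ and $\eta_2$. Therefore
\begin{equation}\label{T2}
T\leq\frac{\la\Omega,m\ra_{L^2}}r\leq\frac1{\cos(1/3)}\leq\frac{18}{17}.
\end{equation}
It follows that $\theta\leq\frac38(p_1\|\eta_1\|+p_2\|\eta_2\|)\leq\frac38T<0.4$.

Theorem \ref{pair} now gives $T>h(\theta)$, where $h(\theta)=\theta+\sqrt{1-2\theta^2}$. This function is concave, with $h(0)=1$, $h(0.1)>1.089$ and $h(0.4)>1.2$. If $\theta\leq0.1$ we get $T>1+0.89\,\theta$, contradicting (\ref{T1}). If $\theta\geq0.1$ we get $T>1.089$, contradicting (\ref{T2}).
\end{proof}

It remains to find the two classes.

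\begin{proof} {\bf (Theorem \ref{main})}
By Aubin's bound we can assume that $2\leq k\leq4$. Let $r=\sqrt{k+7}\geq3$, and suppose that $Y(M,[g])>4\sqrt2\,\pi r$. We can choose $g$ in its conformal class with $s>0$. Let $\omega$ be the class of a self-dual harmonic form with $\omega^2=1$.

The intersection form is indefinite, and it is odd because the signature is not divisible by 8. So it has an orthogonal basis $H,E_1,\dots,E_k$ with $H^2=1$ and $E_l^2=-1$. Choose one for which $a=\omega\cdot H$ is positive and as small as possible. This can be done because the form is definite on $\omega^\perp$. Put $b_l=\omega\cdot E_l$, and arrange that $b_1\geq\dots\geq b_k\geq0$. Then $a^2=1+\sum b_l^2$.

The reflection in $H-E_1-E_2$ sends $H$ to $3H-2E_1-2E_2$. For $k\geq3$ the reflection in $H-E_1-E_2-E_3$ sends it to $2H-E_1-E_2-E_3$. Both preserve the lattice and the positive cone. By minimality, $a\geq b_1+b_2$, and $a\geq b_1+b_2+b_3$ if $k\geq3$.

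Let $F=H-E_1$ and $\epsilon=\omega\cdot F=a-b_1>0$. We have shown that $b_l\leq\epsilon$ for $l\geq2$, and that $\sum_{l\geq2}b_l\leq2\epsilon$. From
$$\epsilon(a+b_1)=\epsilon^2+2\epsilon b_1=1+\sum_{l\geq2}b_l^2\leq1+2\epsilon b_1$$
we see that $\epsilon\leq1$. The class $c=3H-\sum E_l$ is good, and $c\cdot\omega>0$. By Lemma \ref{finite} and Theorem \ref{dirac},
$$3\leq r<c\cdot\omega=2\epsilon+(a+b_1)-\sum_{l\geq2}b_l=2\epsilon+\frac1\epsilon-\sum_{l\geq2}b_l\Big(1-\frac{b_l}\epsilon\Big)\leq2\epsilon+\frac1\epsilon .$$
Since $\epsilon\leq1$, this forces $\epsilon<1/2$.

Now consider the real classes
$$c_t=3E_2+\sum_{l\geq3}E_l+tF,\qquad t\in{\bf R}.$$
All of them have square $-r^2$, and they are characteristic when $t$ is an odd integer. Reverse the orientation of $M$. The signature becomes $k-1$ and the square of $c_t$ becomes $k+7$, so $c_t$ is good for every odd $t$. The new space $\mathcal H^+$ is $\omega^\perp$, and
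$$\|c_t^+\|^2=r^2+(c_0\cdot\omega+t\epsilon)^2,$$
where the dot still denotes the original intersection form. Thus $t\mapsto c_t^+$ runs with speed $\epsilon$ along a line at distance $r$ from the origin. Choose consecutive odd integers such that the point of the line nearest to the origin lies between the two corresponding points. These points are at distance $2\epsilon<1$ from each other, so Lemma \ref{chord} applies. It gives $Y(M,[g])\leq4\sqrt2\,\pi r=4\pi\sqrt{2k+14}$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aubin} T. Aubin, {\it \'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. {\bf 55} (1976), 269--296.

\bibitem{Bar} C. B\"ar, {\it On nodal sets for Dirac and Laplace operators}, Comm. Math. Phys. {\bf 188} (1997), 709--721.

\bibitem{Blair} D. Blair, {\it The ``total scalar curvature'' as a symplectic invariant and related results}, Proceedings of the 3rd Congress of Geometry (Thessaloniki, 1991), 79--83.

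\bibitem{BN} H. Bray and A. Neves, {\it Classification of prime 3-manifolds with Yamabe invariant greater than ${\bf RP}^3$}, Ann. of Math. {\bf 159} (2004), 407--424.

\bibitem{Furuta} M. Furuta, {\it Monopole equation and the $11/8$-conjecture}, Math. Res. Lett. {\bf 8} (2001), 279--291.

\bibitem{GL} M. Gursky and C. LeBrun, {\it Yamabe invariants and spin$^c$ structures}, Geom. Funct. Anal. {\bf 8} (1998), 965--977.

\bibitem{Kobayashi} O. Kobayashi, {\it Scalar curvature of a metric with unit volume}, Math. Ann. {\bf 279} (1987), 253--265.

\bibitem{KM} P. Kronheimer and T. Mrowka, {\it The genus of embedded surfaces in the projective plane}, Math. Res. Lett. {\bf 1} (1994), 797--808.

\bibitem{LeBrun} C. LeBrun, {\it Yamabe constants and the perturbed Seiberg--Witten equations}, Comm. Anal. Geom. {\bf 5} (1997), 535--553.

\bibitem{LeBrun2} C. LeBrun, {\it Yamabe invariants, homogeneous spaces, and rational complex surfaces}, SIGMA {\bf 19} (2023), 027.

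\bibitem{Loren} J. Loren, {\it Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness}, arXiv:2610.18793.

\bibitem{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, {\it A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.

\bibitem{Obata} M. Obata, {\it The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. {\bf 6} (1971), 247--258.

\bibitem{Petean} J. Petean, {\it Metrics of constant scalar curvatures conformal to a Riemannian product with a round sphere}, arXiv:0812.4328.

\bibitem{Schoen} R. Schoen, {\it Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. {\bf 1365}, Springer, 1989, 120--154.

\bibitem{Seaman} W. Seaman, {\it Harmonic two-forms in four dimensions}, Proc. Amer. Math. Soc. {\bf 112} (1991), 545--548.

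\bibitem{Witten} E. Witten, {\it A new proof of the positive energy theorem}, Comm. Math. Phys. {\bf 80} (1981), 381--402.

\end{thebibliography}

\end{document}
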